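\documentclass{article}
\usepackage{amsmath,amssymb}
\title{The Isoperimetric Problem for Polytopes with $2n$ Facets\\ and a Non-Symmetric Vaaler Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\R}{{\bf R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $P\subseteq\R^n$ be a convex polytope of volume $1$ with at most $2n$ facets. Then the surface area of $P$ is at least $2n$, with equality only for the cube. This settles, in all dimensions, a problem solved for $n=3$ by L.~Fejes T\'oth in 1948. More generally, if $k$ divides $n$, the unique optimal shape with $n+k$ facets is the product of $k$ congruent regular simplices. The proof has parallels with the way Szarek and Werner removed symmetry from \v{S}id\'ak's lemma. It also gives a non-symmetric analogue of Vaaler's cube slicing theorem: every $n$-dimensional section of the positive orthant through $(1,\dots,1)$ has volume at least $e^n$.
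\end{abstract}

\section{Introduction}

Let $P$ be a convex polytope in $\R^n$, $n\ge2$, with volume $|P|>0$ and surface area $|\partial P|$. The isoperimetric problem for polytopes asks for the minimum of $|\partial P|^n/|P|^{n-1}$ when the number $N$ of facets is prescribed. For $N=2n$ the natural candidate is the cube, and the question is whether
\begin{equation}\label{cube}
|\partial P|\ \ge\ 2n\,|P|^{(n-1)/n}.
\end{equation}
Lindel\"of [L] showed that an optimal polytope is circumscribed about a ball. For $N=n+1$ the solution is the regular simplex (see [H]), and in the plane it is the regular $N$-gon. In 1948 Fejes T\'oth [F] proved an estimate in $\R^3$ which is sharp for $N=4,6,12$, and so obtained (\ref{cube}) for $n=3$. In high dimensions the minimum of $|\partial P|/|P|^{(n-1)/n}$ is known up to an absolute constant factor, see Gluskin [G], Ball and Pajor [B-P], and Ball, B\"or\"oczky and Naor [B-B-N]. To our knowledge (\ref{cube}) has been open for every $n\ge4$.

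For integers $N>n\ge1$ put
$$k=N-n,\qquad p=\frac Nk,\qquad
V(n,N)=\Big(\frac nN\Big)^{n/2}\Big(\frac{p^{\,p+1/2}}{\Gamma(p+1)}\Big)^{k}.$$
Thus $V(n,2n)=2^n$, while $V(d,d+1)=d^{d/2}(d+1)^{(d+1)/2}/d!$ is the volume of the regular $d$-simplex of inradius $1$. If $n=kd$, then $V(n,N)=V(d,d+1)^k$. Our main result is

\head{Theorem 1.} {\em Let $u_1,\dots,u_N$ be unit vectors in $\R^n$ for which
$$K=\{x\in\R^n:\ \ip{u_j}{x}\le1,\ j=1,\dots,N\}$$
is bounded. Then
$$|K|\ \ge\ V(n,N).$$
Equality holds if and only if $k$ divides $n$ and $K$ is the orthogonal product of $k$ regular simplices of dimension $n/k$ and inradius $1$. In particular, if $N=2n$, then $|K|\ge2^n$, with equality only for a cube.}

\medskip In isoperimetric terms this reads as follows.

\head{Theorem 1A.} {\em If $P\subseteq\R^n$ is a convex polytope with at most $N$ facets, then
$$|\partial P|^n\ \ge\ n^n\,V(n,N)\,|P|^{n-1}.$$
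Equality holds if and only if $k$ divides $n$ and $P$ is an orthogonal product of $k$ congruent regular simplices. In particular, (\ref{cube}) holds whenever $P$ has at most $2n$ facets, with equality only for cubes.}

\medskip The passage from Theorem 1 to Theorem 1A is classical. Let the $u_j$ be the outer normals of $P$, with repetitions if there are fewer than $N$. The support function of $K$ equals $1$ at each $u_j$, so $|\partial P|/n$ is the mixed volume of $P,\dots,P,K$. By Minkowski's inequality [Sc, Theorem 7.2.1] it is at least $|P|^{(n-1)/n}|K|^{1/n}$, with equality exactly when $P$ and $K$ are homothetic.

\medskip The standard tools for bounding $|K|$ from below are \v{S}id\'ak's lemma [Si] on the Gaussian measure of intersections of symmetric slabs, and its counterpart for volume, Vaaler's theorem [V]. The latter says that, for vectors $a_j$ spanning $\R^n$,
\begin{equation}\label{vaaler}
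\big|\{x:\ |\ip{a_j}{x}|\le1\ \mbox{for all } j\}\big|\ \ge\ \frac{2^n}{\sqrt{\det S}},
\qquad S=\sum_j a_j\otimes a_j .
\end{equation}
Both tools require symmetry. A symmetric polytope with $2n$ facets is a parallelepiped, so the whole difficulty of (\ref{cube}) lies in the non-symmetric case. Applying (\ref{vaaler}) to $K\cap(-K)$ gives only $|K|\ge2^{n/2}$.

Szarek and Werner [S-W] found that in \v{S}id\'ak's lemma a condition on first moments can stand in for symmetry. They trade a concave function for a linear one while keeping control of the first moment, and finish with a convexity property of a special function, in their case derived from the Gaussian tail. Our argument for volume has similar features. The first moment enters through a weight $e^{\ip vx}$. The integral of this weight over $K$ is smallest when the weighted centroid of $K$ is the origin, which for symmetric $K$ means $v=0$. We treat all $v$ at once, so that linear terms in the exponent cost nothing, and then replace a concave function by linear majorants. In [S-W] the concave function comes from Ehrhard's inequality. Here it is $\log\Gamma(s+1)-s\log s$, and it comes from the Brascamp--Lieb inequality in the space of linear relations among the $u_j$.

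The same argument gives a one-sided analogue of (\ref{vaaler}).

\head{Theorem 2.} {\em Let $a_1,\dots,a_N\in\R^n$ be such that $K=\{x:\ip{a_j}{x}\le1\ \mbox{for all } j\}$ is bounded, and let $S=\sum_j a_j\otimes a_j$. Then, for every $v\in\R^n$,}
$$\int_K e^{\ip vx}\,dx\ \ge\ \frac{e^n}{\sqrt{\det S}}.$$

With $v=0$ this says that $n$-dimensional sections of $\R^N_+$ through $(1,\dots,1)$ have volume at least $e^n$. It applies in particular to central sections of the regular simplex $\{y\in\R^N_+:\sum y_j=N\}$. The section parallel to an $n$-face has volume $(n+1)^{n+1/2}/n!<e^{n+1}/\sqrt{2\pi}$. So the bound is optimal up to the factor $e/\sqrt{2\pi}<1.085$, in every dimension and codimension. For hyperplane sections an asymptotically sharp bound is due to Tang [T]. For arbitrary codimension, a lower bound of the form $e^NC^{-k}$ with an absolute constant $C$ was obtained by Barvinok and Rudelson [B-R]; Theorem 2 gives $C=e$.

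Several ingredients have earlier sources. The Brascamp--Lieb inequality [B-L] was brought into convex geometry by Ball [B1], [B2], who used it for {\em upper} bounds on volumes of circumscribed polytopes. Independent exponential variables are used to estimate volumes in [B-R]. The bijection in Lemma 7 is a form of Birch's theorem [Bi]. Centering half-spaces by exponential weights is a key step in Mulgund's proof of the weak simplex conjecture [M], which rests on the centered correlation inequalities of [N-T] and [M-N-T].

Theorem 1 for $N=2n$ is the limit, as $t\to0$, of the following non-symmetric statement of \v{S}id\'ak type, which we do not prove.

\head{Problem 3.} {\em Let $u_1,\dots,u_{2n}$ be unit vectors in $\R^n$ and $t>0$. Is the standard Gaussian measure of $\{x:\ip{u_j}{x}\le t\ \mbox{for all } j\}$ at least that of $[-t,t]^n$?}

\medskip Section 2 contains the one-variable estimates. Both theorems are proved in Section 3, using three lemmas which are established in Section 4.

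\section{Preliminaries about the Gamma function}

For $s,r>0$ define
$$\Lambda(s)=\log\Gamma(s+1)-s\log s,\qquad G(s)=\Lambda(s)-\tfrac12\log s,\qquad F(r)=r\,G(1/r),$$
and let $D(s)=-s\Lambda''(s)$.

\head{Proposition 4.} {\em For all $s>0$,
\begin{equation}\label{D}
\frac1{2s+1}<D(s)<\frac1{2s}.
\end{equation}
Consequently $\Lambda$ is strictly concave, while $G$ and $F$ are convex.}

\head{Proof.} We have $\Lambda''(s)=\sum_{i\ge1}(s+i)^{-2}-1/s$. The trapezoid and midpoint rules for the strictly convex function $t^{-2}$ give
$$\frac1s-\frac1{2s^2}<\sum_{i\ge1}\frac1{(s+i)^2}<\frac1{s+1/2},$$
which is (\ref{D}). Hence $\Lambda''<0$, $G''(s)=s^{-1}\big(\frac1{2s}-D(s)\big)>0$ and $F''(r)=r^{-3}G''(1/r)>0$. \hfill$\Box$

\medskip The next statement provides the linear functions that will replace $\Lambda$.

\head{Proposition 5.} {\em Let $p\ge1$. There are a number $\kappa$ and a smooth function $w$ on $(0,1]$ with the following properties.

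\noindent{\rm(i)} For all $q\in(0,1]$ and $s>0$,
$$\Lambda(s)+\tfrac12\log q\ \le\ \kappa-w(q)\,s .$$
When $q=1/p$, equality holds if and only if $s=p$.

\noindent{\rm(ii)} $w$ is concave, and $w(q)\to1$ as $q\to0$.

\noindent{\rm(iii)} $w(q)+\frac12(1-q)\log(1-q)$ is strictly convex on $(0,1)$.}

\head{Proof.} (i) The tangent to $\Lambda$ at a point $z>0$ is $s\mapsto T(z)-W(z)s$, where $W=-\Lambda'$ and $T(z)=\Lambda(z)-z\Lambda'(z)$. We have
$$T'(z)=D(z),\qquad W'(z)=D(z)/z,\qquad T(0+)=0 .$$
By (\ref{D}), $T(z)>\frac12\log(2z+1)$. So $T$ is an increasing diffeomorphism of $(0,\infty)$, and $\kappa=T(p)-\frac12\log p$ is positive. For $q\in(0,1]$ we may therefore define $z=z(q)$ and $w(q)$ by
$$T(z)=\kappa-\tfrac12\log q,\qquad w(q)=W(z).$$
The inequality in (i) now says that $\Lambda$ lies below its tangent at $z(q)$. By strict concavity, equality holds only for $s=z(q)$. Moreover $z(1/p)=p$.

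(ii) Differentiation in $q$ gives $z'=-1/(2qD(z))$. Writing $h(q)=qz(q)$, we get
$$w'=-\frac1{2h},\qquad w''=\frac{h'}{2h^2},\qquad h'=z-\frac1{2D(z)}.$$
By (\ref{D}), $-\frac12<h'<0$, so $w''<0$. As $q\to0$ we have $z\to\infty$, and then $W(z)=1+\log z-\Gamma'(z+1)/\Gamma(z+1)\to1$.

(iii) Since $h(1/p)=1$ and $-\frac12<h'<0$, we have $h(q)\ge1-q/2$ on $(0,1]$. Thus $h^2\ge1-q$, and $w''>-\frac1{4(1-q)}$ on $(0,1)$. The second derivative of $\frac12(1-q)\log(1-q)$ is $\frac1{2(1-q)}$, and (iii) follows. \hfill$\Box$

\head{Remark 6.} When $k$ does not divide $n$, Theorem 1 does not identify the minimum, but for $N\le2n$ it comes close. We have $\log V(n,N)=kf(N/k)$, where
$$f(s)=\frac{s-1}2\log\Big(1-\frac1s\Big)-G(s),\qquad f''(s)<\frac1{2s^2(s-1)}.$$
Let $d=\lfloor n/k\rfloor$, and consider the product of $k$ regular simplices of inradius $1$ whose dimensions equal $d$ or $d+1$ and add up to $n$. Comparing $f$ with its chord over $[d+1,d+2]$, we see that the volume of this product is at most
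$$\exp\Big(\frac{k}{16\,d\,(d+1)^2}\Big)\,V(n,N).$$
Some values, rounded to two decimals, are listed below.

\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
$n$ & $N$ & $V(n,N)$ & Product of simplices\\ \hline\hline
3 & 5 & 10.27 & 10.39\\ \hline
4 & 6 & 27 & 27\\ \hline
4 & 7 & 20.44 & 20.78\\ \hline
4 & 8 & 16 & 16\\ \hline
5 & 7 & 71.77 & 72\\ \hline
\end{tabular}
\end{center}

\section{Proof of Theorems 1 and 2}

We first construct a family of probability densities on $K$ (Lemma 7) and bound them pointwise (Lemma 8). Proposition 5 turns this bound into the exponential of an affine function, whose linear part we cancel by choosing the right member of the family. This yields Theorem 2. Theorem 1 needs in addition an estimate of $\det S$ (Lemma 9).

Let $a_j$, $K$ and $S$ be as in Theorem 2. Let $A$ be the $N\times n$ matrix with rows $a_j$, so that $S=A^TA$, and let $E\subseteq\R^N$ be its range. Since $K$ is bounded, $A$ has rank $n$ and $E$ contains no coordinate vector. In particular $k=N-n\ge1$. Let $B$ be an $N\times k$ matrix whose columns form an orthonormal basis of $E^\perp$, and denote its rows by $b_1,\dots,b_N\in\R^k$. The orthogonal projection onto $E^\perp$ is
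\begin{equation}\label{Q}
Q=BB^T=I-AS^{-1}A^T .
\end{equation}
Its diagonal entries $q_j=|b_j|^2$ satisfy
$$0<q_j\le1,\qquad \sum_j q_j=k .$$

For $x$ in the interior of $K$ put
$$y_j=y_j(x)=1-\ip{a_j}{x}>0,\qquad M=M(x)=\sum_j y_j\,b_j\otimes b_j .$$
The $k\times k$ matrix $M$ is positive definite. For $\tau\in\R^N$ let
$$J_\tau(x)=\det M\int_{\R^k}\exp\Big(\sum_j y_j\,(t_j-e^{t_j})\Big)\,d\xi,
\qquad\mbox{where } t_j=\ip{b_j}{\xi}+\tau_j .$$

\head{Lemma 7.} {\em For every $\tau\in\R^N$,}
$$\sqrt{\det S}\,\int_K\exp\Big(\sum_j\tau_j\ip{a_j}{x}\Big)\,J_\tau(x)\,dx=1 .$$

\head{Lemma 8.} {\em For every $\tau\in\R^N$ and every $x$ in the interior of $K$,}
$$\log J_\tau(x)\ \le\ \tfrac12\log\det M+\sum_j y_j\,F\big(\ip{M^{-1}b_j}{b_j}\big).$$

Both lemmas are proved in Section 4. It is essential that the bound in Lemma 8 does not depend on $\tau$.

\medskip We now pass to linear functions. Fix any $p\ge1$, take $\kappa$ and $w$ from Proposition 5, and write $w_j=w(q_j)$. Fix $x$, and let $g_1,\dots,g_k$ be an orthonormal basis of eigenvectors of $M(x)$, with eigenvalues $\lambda_1,\dots,\lambda_k$. Put
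$$\pi_{ij}=\frac{\ip{b_j}{g_i}^2}{q_j},\qquad s_{ij}=\frac{\lambda_i}{q_j}.$$
Then
\begin{equation}\label{weights}
\sum_i\pi_{ij}=1,\qquad
\sum_i\frac{\pi_{ij}}{s_{ij}}=\ip{M^{-1}b_j}{b_j},\qquad
\sum_j\frac{y_j\pi_{ij}}{s_{ij}}=\frac{\ip{Mg_i}{g_i}}{\lambda_i}=1 .
\end{equation}
The first two identities and the convexity of $F$ give
$$F\big(\ip{M^{-1}b_j}{b_j}\big)\ \le\ \sum_i\frac{\pi_{ij}}{s_{ij}}\,G(s_{ij}).$$
The third gives
$$\tfrac12\log\det M-k\kappa=\sum_{i,j}\frac{y_j\pi_{ij}}{s_{ij}}\big(\tfrac12\log\lambda_i-\kappa\big).$$
Also $G(s_{ij})+\frac12\log\lambda_i=\Lambda(s_{ij})+\frac12\log q_j$. Hence Lemma 8 and Proposition 5 (i) yield
\begin{equation}\label{linear}
\log J_\tau(x)-k\kappa\ \le\ \sum_{i,j}\frac{y_j\pi_{ij}}{s_{ij}}
\Big(\Lambda(s_{ij})+\tfrac12\log q_j-\kappa\Big)\ \le\ -\sum_j w_j\,y_j(x).
\end{equation}

The right hand side is affine in $x$, with coefficients independent of $\tau$. Given $v\in\R^n$, choose
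$$\tau_j=\ip{a_j}{S^{-1}v}-w_j .$$
Then
$$\sum_j\tau_j\ip{a_j}{x}-\sum_j w_jy_j(x)=\ip vx-\sum_j w_j .$$
Substituting (\ref{linear}) in Lemma 7, we obtain our basic estimate
\begin{equation}\label{basic}
\sqrt{\det S}\,\int_K e^{\ip vx}\,dx\ \ge\ \exp\Big(\sum_j w(q_j)-k\kappa\Big).
\end{equation}

\head{Proof of Theorem 2.} Take $p=1$. Since $\Lambda(1)=0$, the equality case of Proposition 5 (i) gives $w(1)=\kappa$. By Proposition 5 (ii), $w(q)\ge(1-q)+\kappa q$. Therefore $\sum_j w(q_j)-k\kappa\ge N-k=n$, and the theorem follows from (\ref{basic}). \hfill$\Box$

\medskip The lengths of the vectors enter only through the following lemma.

\head{Lemma 9.} {\em If all $a_j$ are unit vectors, then $q_j<1$ for all $j$, and}
$$\log\det S\ \le\ -\sum_j(1-q_j)\log(1-q_j).$$

\head{Proof of Theorem 1.} Take $a_j=u_j$, $v=0$ and $p=N/k$. The average of the $q_j$ is $1/p$, and $1-1/p=n/N$. By (\ref{basic}), Lemma 9 and Proposition 5 (iii), in this order,
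\begin{align}
\log|K|\ &\ge\ \sum_j w(q_j)-k\kappa-\tfrac12\log\det S \label{c1}\\
&\ge\ \sum_j\Big(w(q_j)+\tfrac12(1-q_j)\log(1-q_j)\Big)-k\kappa \label{c2}\\
&\ge\ k\big(p\,w(1/p)-\kappa\big)+\frac n2\log\frac nN . \label{c3}
\end{align}
By the equality case of Proposition 5 (i),
$$p\,w(1/p)-\kappa=-\Lambda(p)+\tfrac12\log p=\log\frac{p^{\,p+1/2}}{\Gamma(p+1)}.$$
Thus $|K|\ge V(n,N)$. We saw in the introduction that the products in the statement have exactly this volume.

Suppose conversely that $|K|=V(n,N)$. Equality in (\ref{c3}) and strict convexity force $q_j=1/p$ for all $j$. Equality in (\ref{c1}) means that both inequalities in (\ref{linear}) are equalities for almost every $x\in K$. For such $x$, Proposition 5 (i) gives $s_{ij}=p$, that is $\lambda_i=1$, whenever $\pi_{ij}>0$. By (\ref{weights}), for each $i$ there is a $j$ with $\pi_{ij}>0$. So $M(x)=I$ almost everywhere on $K$. Since $M(x)=I-\sum_j\ip{a_j}{x}\,b_j\otimes b_j$, it follows that
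$$\sum_j\ip{a_j}{x}\ip{b_j}{\xi}\ip{b_j}{\eta}=0\qquad\mbox{for all } x\in\R^n,\ \xi,\eta\in\R^k .$$
In other words, the coordinatewise product of two vectors of $E^\perp$ lies in $E^\perp$. A subalgebra of $\R^N$ is spanned by the indicators of pairwise disjoint sets, which we call blocks. (To see this, apply polynomials without constant term to a generic element.) As all $q_j$ are positive, the $k$ blocks cover $\{1,\dots,N\}$, and $Q$ is the operator of averaging over blocks. Since $q_j=1/p$, each block has $p$ elements. In particular $d=p-1=n/k$ is an integer.

Finally, equality in (\ref{c2}) gives $\det S=(N/n)^n$. As the trace of $S$ is $N$, we must have $S=(N/n)I$. By (\ref{Q}), the Gram matrix of the $u_j$ is $AA^T=(N/n)(I-Q)$. So vectors from different blocks are orthogonal, and distinct vectors from the same block have inner product $-1/d$. These are the facet normals of $k$ regular $d$-simplices lying in mutually orthogonal subspaces, and $K$ is their product. \hfill$\Box$

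\head{Remark 10.} Since (\ref{basic}) holds for every $v$, the bound of Theorem 1 remains true with $\int_Ke^{\ip vx}dx$ in place of $|K|$.

\section{Proofs of the Lemmas}

\head{Proof of Lemma 7.} Define $\Psi:{\rm int}\,K\times\R^k\to\R^N$ by
$$\Psi_j(x,\xi)=\log y_j(x)+\ip{b_j}{\xi}+\tau_j=\log y_j+t_j .$$
We claim that $\Psi$ is a bijection. Given $\zeta\in\R^N$, consider
$$U(x)=\sum_j y_j(x)\big(\log y_j(x)-1+\tau_j-\zeta_j\big),$$
with $0\log0=0$. This function is continuous on the compact set $K$, and it is strictly convex because $A$ has rank $n$. If $x$ is a boundary point of $K$ and $l\ge1$ of the numbers $y_j(x)$ vanish, then
$$U((1-\varepsilon)x)-U(x)=l\,\varepsilon\log\varepsilon+O(\varepsilon),$$
which is negative for small $\varepsilon>0$. Hence the minimum of $U$ is attained in the interior, at its only critical point. An interior point $x$ is critical if and only if the vector $(\zeta_j-\tau_j-\log y_j(x))_j$ is orthogonal to $E$, that is, equals $B\xi$ for some $\xi$. This $\xi$ is unique, which proves the claim.

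Let $Y$ be the diagonal matrix with entries $y_j$. The derivative of $\Psi$ is the $N\times N$ matrix $Y^{-1}[-A,\ YB]$. The matrix $O=[AS^{-1/2},\ B]$ is orthogonal, and
$$O^T\,[-A,\ YB]=\begin{pmatrix}-S^{1/2}&*\\0&M\end{pmatrix}.$$
Thus $\Psi$ is a diffeomorphism whose Jacobian has absolute value
$$\sqrt{\det S}\,\det M\,\prod_j y_j^{-1}.$$

The function $\prod_j\exp(\zeta_j-e^{\zeta_j})$ has integral $1$ over $\R^N$. At $\zeta=\Psi(x,\xi)$ it equals $\prod_j y_j\exp(t_j-y_je^{t_j})$. Changing variables, we get
$$1=\sqrt{\det S}\int_K\det M\int_{\R^k}\exp\Big(\sum_j(t_j-y_je^{t_j})\Big)\,d\xi\,dx .$$
Since $Ax$ is orthogonal to $B\xi$,
$$\sum_j t_j-\sum_j y_jt_j=\sum_j\ip{a_j}{x}\big(\ip{b_j}{\xi}+\tau_j\big)=\sum_j\tau_j\ip{a_j}{x},$$
and the lemma follows. \hfill$\Box$

\medskip For Lemma 8 we use the Brascamp--Lieb inequality [B-L] in the form given by Ball [B1]. If $z_j\in\R^k$ are unit vectors and $\delta_j>0$ satisfy $\sum_j\delta_j\,z_j\otimes z_j=I$, then for all integrable $f_j:\R\to[0,\infty)$,
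\begin{equation}\label{BL}
\int_{\R^k}\prod_j f_j(\ip{z_j}{\eta})^{\delta_j}\,d\eta\ \le\ \prod_j\Big(\int_\R f_j\Big)^{\delta_j}.
\end{equation}

\head{Proof of Lemma 8.} Put
$$r_j=\ip{M^{-1}b_j}{b_j}>0,\qquad z_j=r_j^{-1/2}M^{-1/2}b_j,\qquad \delta_j=y_jr_j .$$
The $z_j$ are unit vectors, and $\sum_j\delta_j\,z_j\otimes z_j=M^{-1/2}MM^{-1/2}=I$. Let
$$f_j(\theta)=\exp\Big(\frac{t-e^t}{r_j}\Big),\qquad\mbox{where } t=\sqrt{r_j}\,\theta+\tau_j .$$
The substitution $\xi=M^{-1/2}\eta$ gives
$$J_\tau(x)=\sqrt{\det M}\int_{\R^k}\prod_j f_j(\ip{z_j}{\eta})^{\delta_j}\,d\eta .$$
With $s=1/r_j$ we have, whatever the value of $\tau_j$,
$$\int_\R f_j=\sqrt s\int_\R e^{s(t-e^t)}\,dt=s^{1/2-s}\,\Gamma(s)=e^{G(s)} .$$
As $\delta_jG(1/r_j)=y_jF(r_j)$, the assertion follows from (\ref{BL}). \hfill$\Box$

\head{Proof of Lemma 9.} By (\ref{Q}), $c_j=1-q_j=\ip{S^{-1}a_j}{a_j}$ is positive. The vectors $z_j=c_j^{-1/2}S^{-1/2}a_j$ are unit vectors in $\R^n$, with $\sum_j c_j\,z_j\otimes z_j=I$ and $\ip{Sz_j}{z_j}=1/c_j$. By the concavity of the logarithm, applied in an eigenbasis of $S$,
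$$\log\det S={\rm tr}\log S=\sum_j c_j\ip{(\log S)z_j}{z_j}\ \le\ \sum_j c_j\log\ip{Sz_j}{z_j}=-\sum_j c_j\log c_j .$$
\hfill$\Box$

\begin{thebibliography}{M-N-T}
\bibitem[B1]{B1} K. Ball: Volumes of sections of cubes and related problems, Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1376, Springer, 1989, 251--260.
\bibitem[B2]{B2} K. Ball: Volume ratios and a reverse isoperimetric inequality, J. London Math. Soc. 44 (1991), 351--359.
\bibitem[B-B-N]{BBN} K. Ball, K. J. B\"or\"oczky, A. Naor: Approximate isoperimetry for convex polytopes, preprint, 2025.
\bibitem[B-P]{BP} K. Ball, A. Pajor: Convex bodies with few faces, Proc. Amer. Math. Soc. 110 (1990), 225--231.
\bibitem[B-R]{BR} A. Barvinok, M. Rudelson: A quick estimate for the volume of a polyhedron, Israel J. Math. (2024).
\bibitem[Bi]{Bi} M. W. Birch: Maximum likelihood in three-way contingency tables, J. Roy. Statist. Soc. Ser. B 25 (1963), 220--233.
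\bibitem[B-L]{BL} H. J. Brascamp, E. H. Lieb: Best constants in Young's inequality, its converse, and its generalization to more than three functions, Adv. Math. 20 (1976), 151--173.
\bibitem[F]{F} L. Fejes T\'oth: The isepiphan problem for $n$-hedra, Amer. J. Math. 70 (1948), 174--180.
\bibitem[G]{G} E. D. Gluskin: Extremal properties of orthogonal parallelepipeds and their applications to the geometry of Banach spaces, Math. USSR Sbornik 64 (1989), 85--96.
\bibitem[H]{H} H. Hadwiger: Vorlesungen \"uber Inhalt, Oberfl\"ache und Isoperimetrie, Springer, 1957.
\bibitem[L]{L} L. Lindel\"of: Propri\'et\'es g\'en\'erales des poly\`edres qui, sous une \'etendue superficielle donn\'ee, renferment le plus grand volume, Math. Ann. 2 (1870), 150--159.
\bibitem[M-N-T]{MNT} E. Milman, S. Nakamura, H. Tsuji: The Gaussian conjugate Rogers--Shephard inequality, arXiv:2602.07981.
\bibitem[M]{M} A. Mulgund: Stochastic domination of Gaussian maxima: a resolution of the weak simplex conjecture, arXiv:2607.14087.
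\bibitem[N-T]{NT} S. Nakamura, H. Tsuji: The Gaussian correlation inequality for centered convex sets and the case of equality, preprint, 2025.
\bibitem[Sc]{Sc} R. Schneider: Convex Bodies: The Brunn--Minkowski Theory, 2nd ed., Cambridge University Press, 2014.
\bibitem[Si]{Si} Z. \v{S}id\'ak: Rectangular confidence regions for the means of multivariate normal distributions, J. Amer. Statist. Assoc. 62 (1967), 626--633.
\bibitem[S-W]{SW} S. J. Szarek, E. Werner: A nonsymmetric correlation inequality for Gaussian measure, J. Multivariate Anal. 68 (1999), 193--211.
\bibitem[T]{T} C. Tang: Simplex slicing: an asymptotically-sharp lower bound, Adv. Math. 451 (2024).
\bibitem[V]{V} J. D. Vaaler: A geometric inequality with applications to linear forms, Pacific J. Math. 83 (1979), 543--553.
\end{thebibliography}
\end{document}
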